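\documentclass[a4paper, 11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{assu}[theorem]{Assumption}

\newcommand{\tc}{\tau_{\mathrm{cov}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bfeta}{\boldsymbol{\eta}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Scaling limits for the cover times of reversible Markov chains,\\
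with an application to $\lambda$-biased random walks on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Consider reversible Markov chains whose resistance metrics and invariant measures converge in the Gromov-Hausdorff-Prohorov sense. We prove that their cover times converge to that of the limiting process if and only if the expected maxima of their Gaussian free fields converge to that of the limiting field. We also identify the limits that arise when this fails. The main ingredient is a uniform estimate on the time needed, after the cover time, for all local times to exceed a small level. It confirms the conjecture of Andriopoulos, Croydon, Margarint and M\'enard that, on a compact resistance space, the cover time is the first time the local times are positive everywhere. For the $\lambda$-biased walk with $\lambda<1$, we deduce a scaling limit on every supercritical Galton-Watson tree with finite mean. On the binary tree, the limit is the ordinary cover time of the boundary process, as conjectured by Croydon.
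\end{abstract}

\section{Introduction}

The cover time of a Markov chain is the first time by which every state has been seen. For reversible chains, its first-order behaviour is known whenever it is much larger than the expected hitting times: it then concentrates \cite{Ald}, at a value determined by the Gaussian free field \cite{Ding,DLP,Zhai}. When the two are comparable, one expects a random limit, but this has been established only in special cases. Here we determine the limit in general.

Our starting point is the $\lambda$-biased walk $X^n$ on the binary tree of depth $n$. This has unit mean holding times, and is $\lambda$ times as likely to jump to the parent of its current position as to any given child. Its cover time $\tc(X^n)$ was studied for $\lambda\geq1$ in \cite{Bai,CLS}. For $\lambda<1$, Croydon \cite[Theorem 1.1]{Cr} showed that
\begin{equation}\label{croy}
\frac{2-\lambda}{4\lambda}\left(\frac{\lambda}{2}\right)^n\tc(X^n)\rightarrow\bar\tau_{\mathrm{cov}}(X^\Sigma)
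\end{equation}
in distribution and with all moments. The right-hand side is the first time at which a certain jump process on the boundary of the tree has dense range. He conjectured that this is the ordinary cover time of $X^\Sigma$, and suggested that the result extends to other trees under technical conditions.

To place \eqref{croy} in its general setting, call a compact metric space $(K,R)$ a \emph{resistance space} if the restriction of $R$ to each finite subset is the effective resistance of a connected network on that subset. A Borel probability measure $\nu$ of full support then determines a Hunt process $X$ on $K$, with local times $L_t(x)$; see Appendix \ref{appa}. If $K$ is finite, with conductances $c$, then $X$ jumps from $x$ to $y$ at rate $c(x,y)/\nu(\{x\})$. Every finite, irreducible, reversible chain is of this form. We write $X_{[0,t]}$ for the range up to time $t$, and set
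\[\tc(X):=\inf\left\{t:\:X_{[0,t]}=K\right\},\qquad\bar\tau_{\mathrm{cov}}(X):=\inf\left\{t:\:\overline{X_{[0,t]}}=K\right\},\]
\[\tau_x(s):=\inf\left\{t:\:L_t(x)>s\right\},\qquad A^\mu_t:=\int_KL_t(x)\mu(dx).\]
Thus $\tau_x:=\tau_x(0)$ is the hitting time of $x$, and $A^\nu_t=t$. The Gaussian free field is the centred Gaussian process $\eta$ that vanishes at a chosen point and satisfies $\E(\eta(x)-\eta(y))^2=R(x,y)$. For $S\subseteq K$, we put
\[\m(S):=\sup_{F\subseteq S\text{ finite}}\E\max_{x\in F}\eta(x),\]
which does not depend on the chosen point. Finally, $B(x,r)$ is the open ball for the metric $d:=\sqrt{R}$.

\begin{assu}\label{assu}
The resistance spaces $K_n$, $n\geq 1$, and $K$ are isometrically embedded in a common compact metric space, in which $K_n\rightarrow K$ in the Hausdorff sense. The points $\rho_n\in K_n$ converge to $\rho$. The probability measures $\mu_n$, with support $K_n$, converge weakly to $\mu$.
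\end{assu}

We let $X^n$ be the process associated with $(K_n,\mu_n)$, started from $\rho_n$. The measure $\mu$ need not have full support, and it does not in the setting of \eqref{croy}. We therefore let $X$ be the process on $K$, started from $\rho$, associated with an arbitrary $\nu$ of full support, and measure time by $A^\mu$. If $\mu$ has full support, one can take $\nu=\mu$, and then $A^\mu_t=t$.

Under Assumption \ref{assu} and a metric entropy condition, Noda \cite{Noda} proved convergence of the processes and their local times (for $\mu$ of full support). As observed in \cite{CLLT}, this only traps the limiting cover time between two quantities: the time to cover $K$, and the first time the local times are positive everywhere. Whether these agree was raised as an open problem in \cite[Remark 7.4]{CLLT}. Equality was proved for the Brownian continuum random tree by Andriopoulos, Croydon, Margarint and M\'enard \cite{ACMM}, whose result has recently been applied to high-dimensional critical percolation \cite{CCF}. In \cite[Problem 1]{ACMM}, equality is conjectured for all spaces satisfying the entropy condition. The Sierpi\'nski gasket \cite{CLLT} and the limit \eqref{croy} were handled by couplings that avoid the question.

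Our main result needs no entropy condition. To state it, we record the roughness of $K_n$ that is lost in the limit through the function
\begin{equation}\label{betadef}
\beta(x):=\lim_{r\rightarrow0}\limsup_{n\rightarrow\infty}\m\left(K_n\cap B(x,r)\right),\qquad x\in K.
\end{equation}
We say that $\beta$ is \emph{regular} if it is unchanged when $\limsup$ is replaced by $\liminf$.

\begin{theorem}\label{main}
Suppose that Assumption \ref{assu} holds.\\
(a) We have $\tc(X^n)\rightarrow A^\mu_{\tc(X)}$ in distribution on $[0,\infty]$ if and only if $\m(K_n)\rightarrow\m(K)$.\\
(b) If $\sup_n\m(K_n)<\infty$ and $\beta$ is regular, then $\tc(X^n)\rightarrow A^\mu_{\tau_\beta}$ in distribution, where
\[\tau_\beta:=\esssup_{x\in K}\tau_x\left(\beta(x)^2/2\right)\]
is the essential supremum of the indicated family of random variables.\\
When $\sup_n\m(K_n)<\infty$, either convergence is accompanied by that of all $L^p$ norms, $1\leq p<\infty$, and the limiting norms are finite.
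\end{theorem}

\begin{rem}
(a) Any sequence of finite reversible chains can be rescaled in time so that $\m(K_n)=1$, which by \cite{DLP} is the natural normalisation. Part (b) then applies along a subsequence (see Lemma \ref{compact}). It therefore describes every first-order limit law for the cover times of such chains. The concentrated case is the one where $K$ is a single point.\\
(b) The condition $\m(K_n)\rightarrow\m(K)$ is automatic if $K_n\subseteq K$. By Dudley's bound and Lemma \ref{gauss}, it also holds if
\[\lim_{\delta\rightarrow0}\limsup_{n\rightarrow\infty}\int_0^\delta\sqrt{\log N(K_n,d,r)}\,dr=0,\]
where $N(K_n,d,r)$ is the number of $r$-balls needed to cover $K_n$. This is weaker than the entropy condition of \cite{Noda}. That condition is checked there for examples including random recursive gaskets, critical Galton-Watson trees with infinite variance, and the critical Erd\H{o}s-R\'enyi graph.\\
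(c) The condition can fail. Attaching $n$ pendant edges of resistance $1/\log n$ to one vertex of $K_n$ leaves $K$ unchanged, but forces $\beta\geq\sqrt2$ at the limiting point.
\end{rem}

The second result proves the conjectures of \cite{ACMM} and \cite{Cr}.

\begin{theorem}\label{identity}
Let $X$ be the process on any resistance space $K$, with any starting point, and let $D\subseteq K$ be countable and dense. Almost-surely,
\[\tc(X)=\bar\tau_{\mathrm{cov}}(X)=\inf\left\{t:\:\inf_{x\in D}L_t(x)>0\right\}.\]
This time is almost-surely finite if $\m(K)<\infty$, and almost-surely infinite otherwise. If the local times are jointly continuous, it equals $\inf\{t:\:L_t(x)>0\text{ for all }x\in K\}$.
\end{theorem}

Both theorems rest on a uniform estimate, whose content is already present for finite chains. For countable $S\subseteq K$ and $r\geq0$, define
\[\sigma_r(S):=\sup_{x\in S}\tau_x(r^2/2).\]
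So $\sigma_0(S)$ is the time taken to visit $S$, and for $r>0$, $\sigma_r(S)$ is a version of the blanket time of \cite{WZ}. Blanket and cover times were shown to be of the same order in \cite{DLP}. We show that they become close as the parameter decreases, uniformly over all chains.

\begin{theorem}\label{uniform}
There is a universal constant $C$ with the following property. If $\m(K)\leq1$, $D\subseteq K$ is countable and dense, $\emptyset\neq S\subseteq D$, $\rho\in K$ and $r\in(0,1/20)$, then
\begin{equation}\label{unif}
E_\rho\left(\sigma_r(D)-\sigma_0(S)\right)\leq\frac{C}{(\log\log(1/r))^{1/4}}+\frac{C}{r}\sqrt{\m(K)-\m(S)}.
\end{equation}
\end{theorem}

We do not claim that the rate in \eqref{unif} is optimal.

Returning to trees, let $T$ be a Galton-Watson tree with mean offspring number $m\in(1,\infty)$, conditioned to survive. Let $Z_n$ be the size of generation $n$, and $T_n$ the subtree of generations $0,\dots,n$. Give resistance $\lambda^j$ to the edges between generations $j$ and $j+1$. For $\lambda<1$, the completion of $T$ is a resistance space $K=T\cup\Sigma$, where $\Sigma$ is the set of infinite rays. Let $\mu$ be the measure on $\Sigma$ that gives mass $\lim_nZ_n(v)/Z_n$ to the rays through $v$, where $Z_n(v)$ counts the descendants of $v$ in generation $n$. Let $X^\Sigma$ be the time change of $X$ by $A^\mu$, which is the process associated with $(\Sigma,R,\mu)$.

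\begin{cor}\label{trees}
Fix $\lambda\in(0,1)$, and let $X^n$ be the $\lambda$-biased walk on $T_n$, started from the root. For almost-every $T$,
\[\frac{m-\lambda}{2m\lambda}\,\frac{\lambda^n}{Z_n}\,\tc(X^n)\rightarrow A^\mu_{\tc(X)}\]
in distribution and with all moments, and the limit takes values in $(0,\infty)$. If $T$ has no leaves, then the limit is $\tc(X^\Sigma)$. In particular, \eqref{croy} holds with $\tc(X^\Sigma)$ as its limit.
\end{cor}

The difficulty in Theorem \ref{uniform} is to exclude points that carry almost no local time even though the whole space has been visited. We first show that, after the cover time, the points with local time at most of order $r^2$ usually form a bounded number of clusters. We then remove these clusters one at a time, by inserting a loop into the trajectory. For an insertion to have bounded cost, its location must be recoverable from the new local times. We recover it as the minimiser of the local time plus the square of a free field with many components. This bounds the time during which the minimal local time is positive but below $r^2$ by the time during which it lies between $r^2$ and a constant multiple of $r^2$. Averaging over scales finishes the argument.

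Several ingredients come from earlier work. The reduction of cover time convergence to positivity of local times is from \cite{ACMM,CLLT}. Lemma \ref{conc} follows \cite{Ding,DLP,Zhai}. Lemma \ref{loops}(a) is the re-rooting property of Le Jan's loop measure \cite{LeJan}. Lemma \ref{signed} is a variant of Lupu's signed isomorphism theorem \cite{Lupu}, and its proof uses the coupling of Lupu and Werner \cite{LW}. The function $\beta$ is an analogue of the It\^o-Nisio oscillation function \cite{IN}.

Section \ref{sec2} treats the spaces and their Gaussian fields. Section \ref{sec3} proves Theorem \ref{uniform} for finite chains, and Section \ref{sec4} deduces the results above. The facts we take from the literature are stated in Appendix \ref{appa}. Throughout, $C$ denotes a universal constant whose value can vary. Multiplying $R$ by $a$ multiplies times and local times by $a$, and $\m$ by $\sqrt a$, so a finite bound on $\m$ can always be taken to be $1$.

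\section{The underlying spaces}\label{sec2}

Since $\eta$ is continuous in $L^2$, a set and its closure have the same value of $\m$. Considering two points gives $\diam(K,d)\leq\sqrt{2\pi}\,\m(K)\leq3\m(K)$. Under Assumption \ref{assu}, we fix for each $x\in K$ points $x_n\in K_n$ converging to $x$, taking $\rho_n$ when $x=\rho$. The free field $\eta_n$ on $K_n$, pinned at $\rho_n$, then satisfies $(\eta_n(x_n))_{x\in F}\rightarrow(\eta(x))_{x\in F}$ in distribution and with all moments, for finite $F$. In particular,
\begin{equation}\label{lsc}
\liminf_{n\rightarrow\infty}\m(K_n)\geq\m(K).
\end{equation}

\begin{lem}\label{compact}
(a) If resistance metrics $R_n$ on a finite set converge to a metric $R$, then $R$ is a resistance metric, and the conductances converge.\\
(b) Any sequence $(K_n,R_n,\mu_n,\rho_n)$ with $\sup_n\m(K_n)<\infty$ has a subsequence along which Assumption \ref{assu} holds and $\beta$ is regular.
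\end{lem}
\begin{proof}
(a) We have $c_n(x,y)\leq1/R_n(x,y)$, and the total conductance across any cut is at least $1/\max R_n$. Hence the conductances are bounded, and every subsequential limit is a connected network with effective resistance $R$. There is at most one such network \cite[Theorem 2.1.12]{AOF}.\\
(b) Sudakov's inequality bounds the covering numbers uniformly in $n$. The compactness theorems of Gromov and Prohorov then give a convergent subsequence, whose limit is a resistance space by (a). By a diagonal argument, we may suppose that $\m(K_n\cap B)$ converges for each ball $B$ with rational radius and centre in a given countable dense subset of $K$. Some such ball lies between $B(x,r/4)$ and $B(x,r)$, so $\beta$ is regular.
\end{proof}

For the rest of this section, we work under the hypotheses of Theorem \ref{main}(b). For $x\in K$, $r>0$ and large $n$, choose a finite set $B_{n,r}(x)\subseteq K_n\cap B(x,r)$ that contains $x_n$ and has $\m(B_{n,r}(x))\geq\m(K_n\cap B(x,r))-r$. Then
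\begin{equation}\label{smallball}
\lim_{r\rightarrow0}\limsup_{n\rightarrow\infty}\left|\m(B_{n,r}(x))-\beta(x)\right|=0.
\end{equation}
For finite $F\subseteq K$, set
\[S_{n,r}(F):=\bigcup_{x\in F}B_{n,r}(x),\qquad\m_\beta(F):=\E\max_{x\in F}\left(\eta(x)+\beta(x)\right).\]

\begin{lem}\label{gauss}
(a) For each finite $F$, $\lim_{r\rightarrow0}\limsup_{n\rightarrow\infty}|\m(S_{n,r}(F))-\m_\beta(F)|=0$.\\
(b) We have $\m(K_n)\rightarrow\sup_F\m_\beta(F)$.
\end{lem}
\begin{proof}
(a) By Theorem \ref{gfacts}(a), $\max_{B_{n,r}(x)}\eta_n-\eta_n(x_n)$ is within $2r$ of its mean $\m(B_{n,r}(x))$ in $L^1$. Now apply \eqref{smallball} and the convergence of $(\eta_n(x_n))_{x\in F}$.\\
(b) The lower bound follows from (a). For the upper bound, note that $\m(K)<\infty$ by \eqref{lsc}, and let $\varpi$ be the measure of Theorem \ref{gfacts}(c). The integrand in that theorem is monotone, so $r^2\log\varpi(B(x,r))\rightarrow0$ as $r\rightarrow0$, for every $x\in K$. Given $\theta>0$, we can thus choose $r_x\in(0,\theta)$ such that
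\[\limsup_{n\rightarrow\infty}\m\left(K_n\cap B(x,3r_x)\right)\leq\beta(x)+\theta,\qquad e^{-\theta^2/(32r_x^2)}\leq\varpi(B(x,r_x)).\]
By compactness and Vitali's covering lemma, there is a finite set $F$ such that the balls $B(x,r_x)$, $x\in F$, are disjoint, and the balls $B(x,3r_x)$, $x\in F$, cover $K$. The latter also cover $K_n$ for large $n$.

Let $Y_x$ be the supremum of $\eta_n-\eta_n(x_n)$ over a countable dense subset of $K_n\cap B(x,3r_x)$, minus its mean. For large $n$, this set is within $4r_x$ of $x_n$, and so
\[\E(Y_x-\theta)_+\leq\int_0^\infty e^{-(\theta+t)^2/(32r_x^2)}dt\leq6\theta\,\varpi(B(x,r_x)).\]
Summing over the disjoint balls gives $\E\max_{x\in F}Y_x\leq7\theta$. Hence $\limsup_n\m(K_n)\leq\m_\beta(F)+8\theta$.
\end{proof}

\section{Stochastic processes on finite networks}\label{sec3}

Let $\Lambda^{x,s}$ denote the field $2L_{\tau_x(s/2)}$ under $P_x$. It has stationary, independent increments in $s$, and $\Lambda^{x,s}(x)=s$. If $\xi$ is an independent free field vanishing at $x$, then the Ray-Knight theorem (Theorem \ref{rkthm}) states that, on every finite set,
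\begin{equation}\label{rk}
\Lambda^{x,s}+\xi^2\overset{d}{=}\left(\xi+\sqrt s\right)^2.
\end{equation}
It follows that, under $P_x$, $L_{\tau_x(s)}(y)$ has mean $s$ and variance $2sR(x,y)$. So for any probability measure $\mu$,
\begin{equation}\label{meanvar}
E_xA^\mu_{\tau_x(s)}=s,\qquad\Var_xA^\mu_{\tau_x(s)}\leq2s\diam(K,R).
\end{equation}
The first lemma holds in any resistance space.

\begin{lem}\label{conc}
Let $S$ be a finite set containing $x$, with $d(x,y)\leq r$ for all $y\in S$. Write $w=\m(S)$.\\
(a) If $a>w+2r$, then $\PP(\min_S\Lambda^{x,a^2}\leq r^2)\leq2r^2/(a-w-2r)^2$.\\
(b) If $0<a<w$, then $\PP(\min_S\Lambda^{x,a^2}>0)\leq r^2/(w-a)^2$.
\end{lem}
\begin{proof}
On the event in (a), choose $y\in S$ with $\Lambda^{x,a^2}(y)\leq r^2$. With conditional probability at least $1/2$, we have $|\xi(y)|\leq r$. By \eqref{rk}, the probability in (a) is therefore at most
\[2\PP\left(\min_S|\xi+a|\leq2r\right)\leq2\PP\left(\max_S\xi\geq a-2r\right).\]
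By the domination in Theorem \ref{rkthm}, the probability in (b) is at most $\PP(\max_S\xi<a)$. As $\max_S\xi$ has mean $w$ and variance at most $r^2$, both claims follow from Chebyshev's inequality.
\end{proof}

Suppose $\m(K)\leq1$ and $D$ is countable. Taking $r=3$ and $a=16$ in (a) gives $P_x(\sigma_1(D)>\tau_x(128))\leq1/4$. By \eqref{meanvar}, we also have $P_x(\tau_x(128)>512)\leq1/4$. The Markov property then yields
\begin{equation}\label{tail}
\sup_{x\in K}P_x\left(\sigma_1(D)>512j\right)\leq2^{-j},\qquad j\geq1.
\end{equation}

For the rest of the section, the space is a finite network $V$ with $\m(V)\leq1$. We write $\mathsf E$ for its edge set, and $c(z):=\sum_yc(z,y)$. We fix $\rho\in V$ and a non-empty $S\subseteq V$. Define measures on $[0,\infty)^V$ by
\[\M:=\int_0^\infty P_\rho(2L_t\in\cdot)\,dt,\qquad M_x:=\int_0^\infty\PP(\Lambda^{x,s}\in\cdot)\,ds.\]
The main quantity to be bounded is
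\[p(r):=E_\rho\left(\sigma_r(S)-\sigma_0(S)\right)=\M\left(0<\min_S\ell\leq r^2\right).\]
Let $\Q$ be the measure $\int_{\mathbb R}\PP(\xi+z\in\cdot)\,dz$ on $\mathbb R^V$. It does not depend on the point where $\xi$ vanishes, and its density is proportional to $\exp(-\frac12\sum_{\{u,v\}\in\mathsf E}c(u,v)(\eta(u)-\eta(v))^2)$. Below, $H$ is a non-negative measurable function on $[0,\infty)^V$, and $\langle f,g\rangle:=\sum_zf(z)g(z)$.

We begin with two identities. The first moves the base point of a loop, and the second inserts a loop into the trajectory.

\begin{lem}\label{loops}
(a) For $x,y\in V$, we have $\gamma(y)M_x(d\gamma)=\gamma(x)M_y(d\gamma)$.\\
(b) For $y\in V$,
\[\int\M(d\ell)\one_{\{\ell(y)>0\}}\int M_y(d\gamma)H(\ell+\gamma)=\int\M(d\ell)\,\ell(y)H(\ell).\]
\end{lem}
\begin{proof}
(a) For $f>0$, let $G_f$ be the inverse of the matrix with diagonal entries $c(z)+f(z)$ and off-diagonal entries $-c(u,v)$. By the Feynman-Kac formula,
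\[\int e^{-\langle f,\gamma\rangle/2}M_x(d\gamma)=2E_x\int_0^\infty e^{-\langle f,L_t\rangle}dL_t(x)=2G_f(x,x).\]
Differentiating in $f(y)$ gives $\int\gamma(y)e^{-\langle f,\gamma\rangle/2}M_x(d\gamma)=4G_f(x,y)^2$, which is symmetric in $x$ and $y$.\\
(b) Put $\Psi(\ell):=E_y\int_0^\infty H(\ell+2L_t)dt$. By the strong Markov property at $\tau_y$ and $\tau_y(s/2)$, the two integrals
\[\int\M(d\ell)\one_{\{\ell(y)>0\}}\E H(\ell+\Lambda^{y,s}),\qquad\int\M(d\ell)\one_{\{\ell(y)>s\}}H(\ell)\]
both equal the expectation of $\Psi(2L_{\tau_y}+\Lambda^{y,s})$, where the two summands are independent. Now integrate over $s$.
\end{proof}

The next result converts the event that $S$ has been visited into a sign constraint on the free field.

\begin{lem}\label{signed}
Let $\mathcal S$ be the set of $\eta\in\mathbb R^V$ that have constant sign on $S$. Then
\[\int\Q(d\eta)\int\M(d\ell)\one_{\{\min_S\ell>0\}}H(\eta^2+\ell)\leq\int_{\mathcal S}\Q(d\eta)\,H(\eta^2)\max_V\eta^2.\]
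\end{lem}
\begin{proof}
Since $dt=\sum_y\nu(\{y\})dL_t(y)$, it is enough to show that, for each $y\in V$,
\begin{equation}\label{signed2}
\int\Q(d\eta)E_\rho\int_0^\infty\one_{\{\min_SL_t>0\}}H(\eta^2+2L_t)dL_t(y)\leq\int_{\mathcal S}\Q(d\eta)|\eta(\rho)\eta(y)|H(\eta^2).
\end{equation}
We may assume that $H$ is bounded with compact support. For $e=\{u,v\}\in\mathsf E$, write $J_e:=c(u,v)\eta(u)\eta(v)$. For $\bn\in\mathbb Z_+^{\mathsf E}$, put
\[g(\eta):=e^{-\frac12\sum_zc(z)\eta(z)^2},\qquad w_\bn(\eta):=g(\eta)\prod_{e}\frac{J_e^{\bn(e)}}{\bn(e)!}.\]
The sum $\sum_\bn w_\bn=g\prod_ee^{J_e}$ is proportional to the density of $\Q$, and we omit the constant from both sides of \eqref{signed2}. Both $w_\bn$ and $\eta(\rho)\eta(y)w_\bn$ are non-negative multiples of a monomial times $g$. They therefore have non-negative integrals against any non-negative function of $\eta^2$.

Take $f>0$ and $\theta\in[0,1]^{\mathsf E}$, and let $G$ be the inverse of the matrix with diagonal entries $c(z)+f(z)$ and off-diagonal entries $-\theta(e)c(e)$. This is the covariance matrix of the Gaussian density proportional to $e^{-\langle f,\eta^2\rangle/2}\sum_\bn\theta^\bn w_\bn$. Let $\mathbf k_t(e)$ be the number of crossings of $e$ by time $t$. Expanding $G$ as a sum over paths gives
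\[G(\rho,y)=E_\rho\int_0^\infty\theta^{\mathbf k_t}e^{-\langle f,L_t\rangle}dL_t(y).\]
We equate the coefficients of $\theta^\bn$ in the resulting formula for the second moment, and apply uniqueness of Laplace transforms. This yields
\[\int\eta(\rho)\eta(y)w_\bn H(\eta^2)d\eta=\sum_{\bn'\leq\bn}\int w_{\bn'}E_\rho\int_0^\infty\one_{\{\mathbf k_t=\bn-\bn'\}}H(\eta^2+2L_t)dL_t(y)\,d\eta,\]
with every term non-negative. Say that $\omega\subseteq\mathsf E$ \emph{connects} $S$ if $S$ lies in one component of $(V,\omega)$. When $\min_SL_t>0$, the support of $\mathbf k_t+\bn'$ connects $S$ for every $\bn'$. So the left-hand side of \eqref{signed2} is at most
\begin{equation}\label{cursum}
\sum_{\bn:\:\mathrm{supp}\,\bn\text{ connects }S}\int\eta(\rho)\eta(y)w_\bn H(\eta^2)d\eta.
\end{equation}

For $\omega\supseteq\mathrm{supp}\,\bn$, define
\[\pi(\bn,\omega):=\prod_{e\in\omega\setminus\mathrm{supp}\,\bn}\left(1-e^{-|J_e|}\right)\prod_{e\notin\omega}e^{-|J_e|}.\]
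These weights are non-negative functions of $\eta^2$, and their sum over $\omega$ is one. We insert them into \eqref{cursum}, and enlarge the sum to all pairs $(\bn,\omega)$ for which $\omega$ connects $S$. For fixed $\omega$,
\[\sum_{\bn:\:\mathrm{supp}\,\bn\subseteq\omega}w_\bn\,\pi(\bn,\omega)=g\prod_{e\in\omega}\left(e^{J_e}-e^{-|J_e|}\right)\prod_{e\notin\omega}e^{-|J_e|}.\]
This expression is non-negative, and vanishes unless $J_e>0$ for all $e\in\omega$. If $\omega$ connects $S$, it thus vanishes for almost-every $\eta\notin\mathcal S$. Its sum over all $\omega$ is $g\prod_ee^{J_e}$, which proves \eqref{signed2}.
\end{proof}

We now consider the set where the local time is small, and a measure of its size:
\[U_r(\ell):=\left\{y\in S:\:\ell(y)\leq r^2\right\},\]
\[\kappa_r(\ell):=r^{-1}\Q\left(|\eta(y)|\leq r\text{ for some }y\in U_r(\ell)\right)=r^{-1}\E\Leb\left(\xi(U_r(\ell))+[-r,r]\right).\]
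Both are non-increasing in $\ell$.

\begin{lem}\label{first}
For $r\in(0,1]$, the following hold.\\
(a) $\int\M(d\ell)\one_{\{\min_S\ell>0\}}\kappa_r(\ell)\leq C$.\\
(b) $\M(\min_S\ell>4r^2,\ \min_V\ell\leq r^2)\leq Cr^{-1}\sqrt{\m(V)-\m(S)}$.
\end{lem}
\begin{proof}
Let $O:=2+\max_V\xi-\min_V\xi$. By Theorem \ref{gfacts}(a), $\E O^5\leq C$. We apply Lemma \ref{signed} twice. On its right-hand side we write $\eta=\xi+z$, and restrict to $\eta>0$ on $S$, at the cost of a factor of two. In both applications, $|\eta|\leq2$ somewhere on the support of the integrand, so that $\max_V\eta^2\leq O^2$.

For (a), take $H(\psi)=\one_{\{\min_S\psi\leq2r^2\}}$. The left-hand side is at least $r$ times the integral in (a). On the right, $0<\min_S\eta\leq\sqrt2r$, which confines $z$ to an interval of length $\sqrt2r$. The right-hand side is therefore at most $Cr$.

For (b), take $H(\psi)=\one_{\{\min_S\psi>4r^2,\ \min_V\psi\leq2r^2\}}$. Since $\Q(|\eta(x)|\leq r)=2r$ for each $x$, the left-hand side is at least $2r$ times the measure in (b). On the right, $\min_V\eta\leq2r<\min_S\eta$, which confines $z$ to an interval of length $Y:=\min_S\xi-\min_V\xi\leq O$. Hence the right-hand side is at most $2\E(YO^2)\leq2(\E Y)^{1/2}(\E O^5)^{1/2}$. Finally, $\E Y=\m(V)-\m(S)$.
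\end{proof}

A bound on $\kappa_r$ splits $U_r$ into a few small clusters. From here on, $k\geq2$ is an integer. We let $N(\ell)$ be the largest size of a subset of $U_r(\ell)$ whose points are at mutual $d$-distance at least $kr$, with $N(\ell)=0$ if $U_r(\ell)$ is empty.

\begin{lem}\label{cluster}
If $\kappa_r(\ell)<k$, then $N(\ell)<k$, and $\m(U_r(\ell)\cap B(x,kr))\leq4k^2r$ for every $x\in U_r(\ell)$.
\end{lem}
\begin{proof}
Suppose $x_1,\dots,x_k\in U_r(\ell)$ are at mutual distance at least $kr$. Any two of the intervals $\xi(x_i)+[-r,r]$ overlap in expected length at most $4r^2/(\sqrt{2\pi}kr)\leq2r/k$. Bonferroni's inequality gives $r\kappa_r(\ell)\geq2kr-\binom k2\frac{2r}{k}\geq kr$, a contradiction.

For the second claim, list $B:=U_r(\ell)\cap B(x,kr)$ as $x_1=x,x_2,\dots$, and let $\xi$ vanish at $x$. The variables $Y_j:=\max_{i\leq j}\xi(x_i)$ have standard deviation at most $kr$. Their means increase from $0$ to $\m(B)$ in steps of at most $kr$. So for each $a\in[0,\m(B)]$, there is a $j$ with $\PP(|Y_j-a|\leq3kr)\geq3/4$. Integrating over $a$,
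\[\tfrac34\m(B)\leq\E\Leb\left(\xi(B)+[-3kr,3kr]\right)\leq3k\,\E\Leb\left(\xi(B)+[-r,r]\right)\leq3k^2r.\]
The middle inequality holds because, for finite $\Gamma\subseteq\mathbb R$, the function $t\mapsto\Leb(\Gamma+[-t,t])$ is concave and vanishes at $0$.
\end{proof}

The central step is to remove one cluster at bounded cost. Set $b:=256k^2r$, and for $j\geq0$ define
\[\Omega_j:=\left\{\ell:\:0<\min_S\ell\leq b^2,\ \kappa_r(\ell)<k,\ \kappa_b(\ell)<k,\ N(\ell)\leq j\right\}.\]

\begin{lem}\label{insert}
For $j\geq1$, we have $\M(\Omega_j\setminus\Omega_{j-1})\leq e^{Ck^2\log k}\,\M(\Omega_{j-1})$.
\end{lem}
\begin{proof}
Let $q:=32k^2+1$. For $\psi\in[0,\infty)^V$, let $h(\psi):=\min_S\sqrt\psi$, and let $y(\psi)$ be the first minimiser in a fixed ordering of $S$. For $y\in S$, define
\[\Phi_y(\psi):=\frac{\one_{\{y(\psi)=y,\ 0<h(\psi)<b\}}}{\psi(y)},\qquad W_y(\ell):=\one_{\Omega_{j-1}}(\ell)\int\Q^{\otimes q}(d\bfeta)\,\Phi_y\left(\ell+|\bfeta|^2\right),\]
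where $|\bfeta|^2:=\eta_1^2+\dots+\eta_q^2$. We will estimate in two ways the function
\[\Theta(\ell):=\sum_{y\in S}\int M_y(d\gamma)W_y(\ell+\gamma).\]

\emph{Step 1: upper bound.} If $h(\ell+|\bfeta|^2)<b$, then each $|\eta_i|$ is at most $b$ somewhere on $U_b(\ell)$. Hence
\[\sum_{y\in S}\ell(y)W_y(\ell)\leq\one_{\Omega_{j-1}}(\ell)\left(b\kappa_b(\ell)\right)^q\leq(kb)^q\one_{\Omega_{j-1}}(\ell).\]
Lemma \ref{loops}(b) now gives
\begin{equation}\label{upper}
\int\M(d\ell)\one_{\{\min_S\ell>0\}}\Theta(\ell)\leq(kb)^q\,\M(\Omega_{j-1}).
\end{equation}

\emph{Step 2: moving the base point.} Fix $\ell\in\Omega_j\setminus\Omega_{j-1}$. Since $N(\ell)=j\geq1$, we can choose $x\in U_r(\ell)$. Let $\bxi=(\xi_1,\dots,\xi_q)$ consist of independent free fields vanishing at $x$, independent of $\Lambda^{x,\cdot}$. Lemma \ref{loops}(a) implies $M_y(d\gamma)\geq\frac{\gamma(y)}{\gamma(x)}M_x(d\gamma)$, and so
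\begin{equation}\label{lower1}
\Theta(\ell)\geq\int_{\mathbb R^q}d\bw\int_0^\infty\frac{ds}{s}\,\E\left(\one_{\Omega_{j-1}}(\ell+\Lambda^{x,s})\,\Xi_{s,\bw}\right),
\end{equation}
where
\[\Xi_{s,\bw}:=\sum_{y\in S}\Lambda^{x,s}(y)\,\Phi_y\left(\ell+\Lambda^{x,s}+|\bxi+\bw|^2\right)\in[0,1].\]

Suppose that $\Xi_{s,\bw}>0$, and that $\Lambda^{x,s}>r^2$ on $U_r(\ell)\cap B(x,kr)$. The first condition gives $\min_S(\ell+\Lambda^{x,s})<b^2$. The second gives $U_r(\ell+\Lambda^{x,s})\subseteq U_r(\ell)\setminus B(x,kr)$. Any $kr$-separated subset of this set can be extended by $x$, so $N(\ell+\Lambda^{x,s})\leq j-1$. As $\kappa_r$ and $\kappa_b$ are non-increasing, we conclude that $\ell+\Lambda^{x,s}\in\Omega_{j-1}$.

If $s\geq b^2/32$, then $\sqrt s\geq45k^2r$. By Lemmas \ref{conc}(a) and \ref{cluster}, the second condition then fails with probability at most
\[\frac{2k^2r^2}{(45k^2r-4k^2r-2kr)^2}\leq\frac{1}{512k^2}=:\varepsilon.\]
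For such $s$, the expectation in \eqref{lower1} is therefore at least $\E\Xi_{s,\bw}-\varepsilon$.

By rotation invariance and \eqref{rk}, $|\bxi+\bw|^2$ is distributed as $|\bxi|^2$ plus an independent copy of $\Lambda^{x,|\bw|^2}$. Write $z^2:=s+|\bw|^2$. Since $\Lambda^{x,\cdot}$ has exchangeable increments, $\E(\Lambda^{x,s}\mid\Lambda^{x,z^2})=sz^{-2}\Lambda^{x,z^2}$. Thus
\begin{equation}\label{gdef}
\E\Xi_{s,\bw}=\frac{s}{z^2}G(z),\qquad\text{where }G(z):=\E\sum_{y\in S}\Lambda^{x,z^2}(y)\,\Phi_y\left(\ell+\Lambda^{x,z^2}+|\bxi|^2\right).
\end{equation}

\emph{Step 3: the loop visits the minimiser.} We claim that there is an interval $I\subseteq[b/4,\infty)$, of length at most $4kb$, such that
\begin{equation}\label{touch}
\int_IG(z)dz\geq\frac{b}{32k}.
\end{equation}
Let $\psi_z:=\ell+(\xi_1+z)^2+\sum_{i\geq2}\xi_i^2$, $h_z:=h(\psi_z)>0$ and $y_z:=y(\psi_z)$. Define
\[u_1(z):=\frac{\xi_1(y_z)+z}{h_z},\qquad u_i(z):=\frac{\xi_i(y_z)}{h_z}\quad(2\leq i\leq q),\]
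so that $\sum_iu_i(z)^2\leq1$. By \eqref{rk}, we may replace $(\xi_1+z)^2$ by $\xi_1^2+\Lambda^{x,z^2}$ when computing the expectation of $(u_1^2-u_2^2)\one_{\{h_z<b\}}$. The contributions of $\xi_1^2$ and $\xi_2^2$ then cancel by symmetry, leaving
\begin{equation}\label{gid}
G(z)=\E\left(u_1(z)^2-u_2(z)^2;\:h_z<b\right).
\end{equation}

If $h_z<b$, then $|\xi_1+z|\leq b$ somewhere on $U_b(\ell)$. Consequently,
\begin{equation}\label{occ}
\int_{\mathbb R}\PP(h_z<b)dz\leq b\kappa_b(\ell)<kb.
\end{equation}
Put $z_0:=b/4$. By \eqref{occ}, there is a $z_1\in[z_0,z_0+4kb]$ with $\PP(h_{z_1}<b)\leq1/4$. We take $I:=[z_0,z_1]$. Evaluating $\psi_{z_0}$ at $x$ shows that $h_{z_0}\leq(r^2+z_0^2)^{1/2}\leq b/2$. Moreover, $z\mapsto h_z$ is a minimum of finitely many smooth $1$-Lipschitz functions, so its derivative is $u_1(z)$ for almost-every $z$. Hence
\[\int_I\E\left(u_1(z);\:h_z<b\right)dz=\E(h_{z_1}\wedge b)-\E(h_{z_0}\wedge b)\geq\frac b4.\]
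By Cauchy-Schwarz and \eqref{occ}, it follows that $\int_I\E(u_1(z)^2;\,h_z<b)dz\geq b/(16k)$. On the other hand, $u_2,\dots,u_q$ play symmetric roles, and so
\[\int_I\E\left(u_2(z)^2;\:h_z<b\right)dz\leq\frac{kb}{q-1}=\frac{b}{32k}.\]
Together with \eqref{gid}, these two bounds prove \eqref{touch}.

\emph{Step 4: conclusion.} In \eqref{lower1}, change variables from $s$ to $z$, and restrict to $z\in I$ and $|\bw|\leq z/\sqrt2$. On this region, $s\geq z^2/2\geq b^2/32$. By Step 2, the expectation in \eqref{lower1} is thus at least $sz^{-2}(G(z)-2\varepsilon)_+$. The ball $\{|\bw|\leq z/\sqrt2\}$ contains a cube of side $z\sqrt{2/q}$. Therefore
\[\Theta(\ell)\geq2\left(\frac2q\right)^{q/2}\left(\frac b4\right)^{q-1}\int_I\left(G(z)-2\varepsilon\right)dz\geq\frac{b^q}{8k(8q)^{q/2}},\]
where we have used that the integral is at least $b/(32k)-8\varepsilon kb=b/(64k)$. Comparing with \eqref{upper} gives $\M(\Omega_j\setminus\Omega_{j-1})\leq8k^{q+1}(8q)^{q/2}\M(\Omega_{j-1})$, as required.
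\end{proof}

\begin{prop}\label{finite}
Theorem \ref{uniform} holds when $K=V$ is finite.
\end{prop}
\begin{proof}
Suppose $b=256k^2r\leq1$. By Lemma \ref{cluster}, if $0<\min_S\ell\leq r^2$, then either $\ell\in\Omega_{k-1}$ or $\kappa_r(\ell)\vee\kappa_b(\ell)\geq k$. Also, $\Omega_0\subseteq\{r^2<\min_S\ell\leq b^2\}$. Applying Lemma \ref{first}(a) with Markov's inequality, and Lemma \ref{insert} a total of $k-1$ times, we obtain
\begin{equation}\label{recursion}
p(r)\leq\frac Ck+e^{Ck^3\log k}\left(p(256k^2r)-p(r)\right).
\end{equation}
For small $r$, take
\[k:=\left\lfloor(\log\log(1/r))^{1/4}\right\rfloor,\qquad J:=\left\lfloor\frac{\log(1/r)}{\log(256k^2)}\right\rfloor,\]
and average \eqref{recursion} over the scales $(256k^2)^ir$, $0\leq i<J$. The function $p$ is non-decreasing, and $p(1)\leq1024$ by \eqref{tail}. So
\[p(r)\leq\frac Ck+\frac{1024\,e^{Ck^3\log k}}{J}.\]
As $J\geq e^{k^4}/\log(256k^2)-1$, this gives $p(r)\leq C(\log\log(1/r))^{-1/4}$. After increasing $C$, the bound holds for all $r\leq1/10$. Finally,
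\[E_\rho\left(\sigma_r(V)-\sigma_0(S)\right)\leq p(2r)+E_\rho\left(\sigma_r(V)-\sigma_{2r}(S)\right)_+,\]
and the last term is the measure estimated in Lemma \ref{first}(b).
\end{proof}

\section{Proof of main results}\label{sec4}

We now return to general resistance spaces. The first lemma deals with the jumps of the process.

\begin{lem}\label{closed}
For each $x\in K$, it $P_x$-a.s.\ holds that $X_{[0,t]}$ is closed for all $t$. Consequently, $\tc(X)=\bar\tau_{\mathrm{cov}}(X)=\sigma_0(D)$ almost-surely, for every countable dense set $D$.
\end{lem}
\begin{proof}
Under $P_y$, the local time at $y$ is continuous, becomes positive at once, and grows only when $X$ is at $y$. So every interval $(0,\delta)$ contains uncountably many visits to $y$, and some of these are continuity times of $X$. The jump times are exhausted by countably many stopping times. By the strong Markov property, almost-surely, for every jump time $s$ and every $\delta>0$, there is a continuity time $u\in(s,s+\delta)$ with $X_u=X_s$.

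Under $P_\nu$, symmetry implies that $(X_{(t-u)-})_{0\leq u<t}$ and $(X_u)_{0\leq u<t}$ have the same law. Hence, $P_\nu$-a.s., for every jump time $s$ and every $\delta>0$, there is a $u\in(s-\delta,s)$ with $X_u=X_{s-}$. The strong Markov property at $\tau_x$ transfers this statement to $P_x$. The closure of $X_{[0,t]}$ is obtained by adding left limits, so the first claim follows. The second is immediate, since $\bar\tau_{\mathrm{cov}}(X)\leq\sigma_0(D)\leq\tc(X)$.
\end{proof}

Next we compare different clocks. Write $\mathcal W$ for the $L^1$-Wasserstein distance with respect to $d$.

\begin{lem}\label{clock}
For probability measures $\mu,\mu'$ on $K$ and $s>0$,
\[E_\rho\sup_{t\leq\tau_\rho(s)}\left|A^\mu_t-A^{\mu'}_t\right|\leq\left(\diam(K,d)+3\sqrt s\right)\mathcal W(\mu,\mu').\]
\end{lem}
\begin{proof}
By integrating over a coupling, it suffices to treat $\mu=\delta_x$ and $\mu'=\delta_y$. By a time change, we may then take $K=\{\rho,x,y\}$. Let $g$ be the potential of a unit current from $x$ to $y$. Its oscillation and its energy both equal $R(x,y)$. The process $g(X_t)-g(\rho)+L_t(x)-L_t(y)$ is a martingale, and its bracket at time $\tau_\rho(s)$ has mean
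\[s\sum_{u,v}c(u,v)(g(u)-g(v))^2=2sR(x,y).\]
By Doob's inequality, the expectation in the statement is at most $R(x,y)+2\sqrt{2sR(x,y)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
By approximating $S$ from within and enlarging $D$, we may assume that $S$ is finite and $\rho\in D$. Choose finite sets $F_i\uparrow D$ containing $S\cup\{\rho\}$, and probability measures $\nu_i$ with support $F_i$ that converge weakly to $\nu$. Applied to the time change of $X$ by $A^{\nu_i}$, Proposition \ref{finite} shows that the mean of $A^{\nu_i}_{\sigma_r(F_i)}-A^{\nu_i}_{\sigma_0(S)}$ is at most the right-hand side of \eqref{unif}. By Lemma \ref{clock}, along a subsequence, $A^{\nu_i}_t\rightarrow t$ locally uniformly, almost-surely. Moreover, $\sigma_r(F_i)\uparrow\sigma_r(D)$, which is finite by \eqref{tail}. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{identity}]
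We have $\inf\{t:\inf_DL_t>0\}=\lim_{r\downarrow0}\sigma_r(D)\geq\sigma_0(D)$. If $\m(K)<\infty$, then Theorem \ref{uniform} with $S=D$ shows that equality holds almost-surely, and the common value is finite by \eqref{tail}. If $\m(K)=\infty$, then Lemma \ref{conc}(b) gives $P_\rho(\sigma_0(D)\leq\tau_\rho(s))=0$ for every $s$, so $\sigma_0(D)=\infty$. In both cases, we conclude by Lemma \ref{closed}. The final assertion follows from the compactness of $K$.
\end{proof}

From now on, Assumption \ref{assu} is in force, and a superscript $n$ refers to $X^n$. Suppose $\m(K_n)\leq1$, and let $S\subseteq K_n$ be finite and non-empty. Optimising over $r$ in Theorem \ref{uniform}, and using Lemma \ref{closed}, we obtain
\begin{equation}\label{subset}
0\leq E\left(\tc(X^n)-\sigma^n_0(S)\right)\leq\omega\left(\m(K_n)-\m(S)\right),
\end{equation}
where $\omega$ is a universal non-decreasing function with $\omega(0+)=0$. It remains to understand the cover times of suitable sets $S$, which is done in the next two lemmas.

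\begin{lem}\label{fdd}
For finite $F\subseteq K$ and $s:F\rightarrow[0,\infty)$, set $\zeta_n:=\max_{x\in F}\tau^n_{x_n}(s(x))$ and $\zeta:=\max_{x\in F}\tau_x(s(x))$. Then $\zeta_n\rightarrow A^\mu_\zeta$ in distribution.
\end{lem}
\begin{proof}
Given $\varepsilon>0$, choose a finite set $F'\supseteq F\cup\{\rho\}$ and a probability measure $\mu'$ on $F'$ with $\mathcal W(\mu,\mu')<\varepsilon$. Its image $\mu_n'$ under $x\mapsto x_n$ satisfies $\mathcal W(\mu_n,\mu_n')<\varepsilon$ for large $n$.

The vector $(L^n_{\zeta_n}(x_n))_{x\in F'}$ is a functional of the time change of $X^n$ by the uniform measure on $\{x_n:x\in F'\}$. By Lemma \ref{compact}(a), the jump rates of this finite chain converge, and so its law on bounded time intervals converges in total variation. Hence the vector converges in distribution to $(L_\zeta(x))_{x\in F'}$. In particular, $A^{n,\mu_n'}_{\zeta_n}\rightarrow A^{\mu'}_\zeta$ in distribution, and $L^n_{\zeta_n}(\rho_n)$ is tight. By this tightness and Lemma \ref{clock}, both $\zeta_n-A^{n,\mu_n'}_{\zeta_n}$ and $A^\mu_\zeta-A^{\mu'}_\zeta$ tend to zero in probability, as $n\rightarrow\infty$ and then $\varepsilon\rightarrow0$.
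\end{proof}

\begin{lem}\label{local}
Under the hypotheses of Theorem \ref{main}(b), for each $x\in K$ and $\varepsilon>0$,
\[\lim_{r\rightarrow0}\limsup_{n\rightarrow\infty}P\left(\left|\sigma_0^n(B_{n,r}(x))-\tau^n_{x_n}\left(\beta(x)^2/2\right)\right|>\varepsilon\right)=0.\]
\end{lem}
\begin{proof}
Write $B:=B_{n,r}(x)$, $\sigma:=\sigma_0^n(B)$ and $s_0:=\beta(x)^2/2$. All limits below are taken in the order of the statement. We have $\sigma\geq\tau^n_{x_n}$, and $E|\tau^n_{x_n}(s)-\tau^n_{x_n}(s_0)|=|s-s_0|$ by \eqref{meanvar}. So it suffices to show that $P(\sigma>\tau^n_{x_n}(s))\rightarrow0$ for $s>s_0$, and that $P(\sigma\leq\tau^n_{x_n}(s))\rightarrow0$ for $0<s<s_0$.

The first claim follows from Lemma \ref{conc}(a), \eqref{smallball} and the strong Markov property at $\tau^n_{x_n}$. For the second, by the strong Markov property at the entrance time of $B$, it is enough to bound $P_y(\sigma\leq\tau^n_{x_n}(s))$ uniformly over $y\in B$. Take $\theta>0$ with $s+\theta<s_0$. Started from $x_n$, the local time accumulated at $x_n$ before hitting $y$ has mean $R_n(x_n,y)\leq4r^2$. The strong Markov property at that hitting time gives
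\[P_y\left(\sigma\leq\tau^n_{x_n}(s)\right)\leq P_{x_n}\left(\sigma\leq\tau^n_{x_n}(s+\theta)\right)+4r^2/\theta.\]
The right-hand side tends to zero by Lemma \ref{conc}(b) and \eqref{smallball}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start with (b), and normalise so that $\m(K_n)\leq1$. An essential supremum is attained along a countable subfamily. With Lemma \ref{gauss}(b), this allows us to choose increasing finite sets $F_i\subseteq K$ such that
\[\m_\beta(F_i)\rightarrow\lim_n\m(K_n),\qquad\zeta^i:=\max_{x\in F_i}\tau_x\left(\beta(x)^2/2\right)\uparrow\tau_\beta\quad\text{almost-surely}.\]
By \eqref{subset} and Lemma \ref{gauss}(a),
\[\lim_{i\rightarrow\infty}\limsup_{r\rightarrow0}\limsup_{n\rightarrow\infty}E\left|\tc(X^n)-\sigma_0^n(S_{n,r}(F_i))\right|=0.\]
By Lemma \ref{local}, we may replace $\sigma_0^n(S_{n,r}(F_i))$ by $\max_{x\in F_i}\tau^n_{x_n}(\beta(x)^2/2)$, with an error that vanishes in probability. By Lemma \ref{fdd}, the latter variable converges in distribution to $A^\mu_{\zeta^i}$. Since $A^\mu_{\zeta^i}\uparrow A^\mu_{\tau_\beta}$, part (b) follows. The claim about $L^p$ norms, in both (a) and (b), follows from the uniform tail bound \eqref{tail}.

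We turn to (a), and first suppose that $\m(K_n)\rightarrow\infty$. The diameters are bounded, so Lemma \ref{conc}(b) gives $P(\tc(X^n)\leq\tau^n_{\rho_n}(s))\rightarrow0$ for each $s$. By \eqref{meanvar}, $P(\tau^n_{\rho_n}(s)\leq s/2)$ is small for large $s$, uniformly in $n$. Thus $\tc(X^n)\rightarrow\infty$ in probability. Also, $A^\mu_\infty=\infty$ by \eqref{meanvar}. In view of \eqref{lsc} and Theorem \ref{identity}, both statements in (a) therefore hold when $\m(K)=\infty$. From now on we assume $\m(K)<\infty$, so that $A^\mu_{\tc(X)}$ is finite.

Suppose $\m(K_n)\rightarrow\m(K)$. Take finite sets $F_i$ increasing to a dense set $D$, and let $F_{i,n}:=\{x_n:x\in F_i\}$. Then $\m(K_n)-\m(F_{i,n})\rightarrow0$ as $n\rightarrow\infty$ and then $i\rightarrow\infty$. By \eqref{subset} and Lemma \ref{fdd} with $s\equiv0$, we find that $\tc(X^n)$ converges in distribution to $A^\mu_{\sigma_0(D)}=A^\mu_{\tc(X)}$.

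Conversely, suppose that $\m(K_n)$ does not converge to $\m(K)$. By \eqref{lsc}, we may pass to a subsequence along which it has a limit in $(\m(K),\infty]$. If this limit is infinite, then the cover times diverge, and we are done. Otherwise, pass to a further subsequence along which $\beta$ is regular. Since $\tau_\beta\geq\tc(X)$, by (b) it suffices to prove that
\begin{equation}\label{strict}
P_\rho\left(A^\mu_{\tau_\beta}>A^\mu_{\tc(X)}\right)>0.
\end{equation}
Let $\beta_0(x):=\lim_{r\rightarrow0}\m(K\cap B(x,r))$, which is the function \eqref{betadef} for the constant sequence. Applying Lemma \ref{gauss}(b) to both sequences, we find a point $x$ with $\beta(x)>\beta_0(x)$. Choose
\[\beta_0(x)^2/2<s_1<s_2<s_3:=\beta(x)^2/2,\]
and let $D$ be a countable dense set containing $x$.

By Lemma \ref{conc}(a), there is a ball $B=B(x,r)$ such that $P_x(\sigma_0(D\cap B)\leq\tau_x(s_1))\geq1/2$. The excursions from $x$ form a Poisson point process indexed by local time. Those that leave $B$ occur at a finite rate, since paths are right-continuous. As the cover time is finite, there is a $j$ such that, with positive probability, the first $j$ of these excursions visit all of $D\setminus B$. (If $D\subseteq B$, take $j=0$.) The excursions are independent of the local times at which they occur. So, with positive probability, $D\setminus B$ is visited by time $\tau_x(s_2-s_1)$. The strong Markov property then gives $P_\rho(\tc(X)\leq\tau_x(s_2))>0$.

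On this last event, $A^\mu_{\tau_\beta}-A^\mu_{\tc(X)}\geq A^\mu_{\tau_x(s_3)}-A^\mu_{\tau_x(s_2)}$. The right-hand side is independent of the event, and has mean $s_3-s_2>0$. This proves \eqref{strict}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{trees}]
The space $K$ is compact, because each generation is finite and $\lambda<1$. Its finite subsets embed isometrically in finite weighted trees, so it is a resistance space. The increments of $\eta$ along the edges are independent Gaussian variables, and therefore
\[\m(K)\leq\sum_{j\geq0}\lambda^{j/2}\sqrt{2\log(1+Z_{j+1})}.\]
This is almost-surely finite, as $\sup_jm^{-j}Z_j<\infty$. The sets $T_n$ increase to a dense subset of $K$, so $T_n\rightarrow K$ in the Hausdorff sense and $\m(T_n)\uparrow\m(K)$.

The walk $X^n$ is associated with the measure that gives each $v\in T_n$ the total conductance of the edges of $T_n$ at $v$. The mass of this measure is $b_n:=2\sum_{j=1}^nZ_j\lambda^{1-j}$. If $\mu_n$ is its normalisation, then the process associated with $(T_n,\mu_n)$ is $(X^n_{b_nt})_{t\geq0}$.

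By the Seneta-Heyde theorem \cite{Heyde}, there are constants $c_n$ with $c_{n+1}/c_n\rightarrow m$ such that $Z_n/c_n$ converges almost-surely to a finite limit, which is positive on survival. Apply this to the subtree at each vertex. We find that $Z_{n+1}/Z_n\rightarrow m$, and that $Z_n(v)/Z_n$ has a limit, which is positive if $v$ has infinitely many descendants. Thus $\mu$ is well-defined with support $\Sigma$, and
\[b_n\sim\frac{2m\lambda}{m-\lambda}Z_n\lambda^{-n}.\]
The $\mu_n$-measure of the subtree at $v$ is $b_n^{-1}(2\sum_{j\leq n}Z_j(v)\lambda^{1-j}+O(1))$, which also tends to $\lim_nZ_n(v)/Z_n$. The closures of these subtrees are open and closed, with diameters tending to zero, and so $\mu_n\rightarrow\mu$ weakly. Theorem \ref{main}(a) now gives the convergence.

By \eqref{support} below, $A^\mu$ increases immediately after the hitting time of any given point of $\Sigma$. Since $\Sigma$ has more than one point, the limit is positive. The same observation shows that $X^\Sigma$ first hits $x\in\Sigma$ at time $A^\mu_{\tau_x}$.

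Finally, suppose $T$ has no leaves, and let $D\subseteq\Sigma$ be countable and dense in $\Sigma$. Every $v\in T$ lies on some ray $x\in D$. The network induced on $\{\rho,v,x\}$ is a path, so $\tau_v\leq\tau_x$. Hence $\tc(X)=\sigma_0(T)=\sigma_0(D)$. Applying Lemma \ref{closed} to $X^\Sigma$, we conclude that $\tc(X^\Sigma)=\sup_{x\in D}A^\mu_{\tau_x}=A^\mu_{\tc(X)}$.
\end{proof}

\appendix

\section{Background on resistance forms and Gaussian fields}\label{appa}

The first theorem collects standard facts about resistance forms. We refer to \cite[Theorems 8.4, 9.4 and 9.9]{Kigres}, \cite[Theorem 6.2.1]{FOT} and \cite[Section 2]{CHK}.

\begin{theorem}\label{hunt}
Let $(K,R)$ be a resistance space, and $\nu$ a Borel probability measure of full support.\\
(a) The associated resistance form is a regular Dirichlet form on $L^2(K,\nu)$. It defines a conservative, $\nu$-symmetric Hunt process $X$ from every starting point, and each point is hit almost-surely.\\
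(b) The process has jointly measurable local times, which are occupation densities with respect to $\nu$. For each $x$, $L(x)$ is a continuous additive functional that grows only when $X$ is at $x$, and $P_x(L_t(x)>0\text{ for all }t>0)=1$.\\
(c) For any Borel probability measure $\mu$, $A^\mu$ is a continuous additive functional. If $\alpha$ is its right-continuous inverse, then $(X_{\alpha(t)})_{t\geq0}$ is the process associated with $(\mathrm{supp}\,\mu,R,\mu)$.
\end{theorem}

When $\mu$ has finite support, the process in (c) is the Markov chain on the corresponding network, and its local times are $L_{\alpha(t)}(x)$. This is how results about the local times of finite chains are applied to finite subsets of $K$.

The identity in the next theorem is from \cite{EKMRS}. The domination is due to Lupu \cite{Lupu} and Zhai \cite[Theorem 3.1]{Zhai}.

\begin{theorem}\label{rkthm}
On a finite network, let $\xi$ be a free field vanishing at $x$, independent of $X$. Under $P_x$, the field $L_{\tau_x(s)}+\frac12\xi^2$ is distributed as $\frac12(\xi+\sqrt{2s})^2$. Moreover, $(2L_{\tau_x(s)})^{1/2}$ is stochastically dominated by $(\xi+\sqrt{2s})_+$.
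\end{theorem}

One consequence is that
\begin{equation}\label{support}
P_x\left(A^\mu_t>0\text{ for all }t>0\right)=1,\qquad x\in\mathrm{supp}\,\mu.
\end{equation}
Indeed, the $\mu$-average of $L_{\tau_x(s)}$ over $B(x,r)$ has mean $s$ and variance at most $2sr^2$. So $P_x(A^\mu_{\tau_x(s)}=0)\leq2r^2/s$ for every $r>0$, and we can let $r\rightarrow0$ and then $s\rightarrow0$.

Lastly, we recall Gaussian concentration and Sudakov's inequality \cite[Theorems 5.8 and 13.4]{BLM}, together with Talagrand's majorizing measure theorem \cite{Tala}.

\begin{theorem}\label{gfacts}
Suppose $\m(K)<\infty$.\\
(a) If $S$ is countable and $d(x,y)\leq r$ for all $y\in S$, then $Y:=\sup_S\eta-\eta(x)$ has mean $\m(S)$ and variance at most $r^2$. Moreover, $\PP(Y-\m(S)>t)\leq e^{-t^2/(2r^2)}$ for $t>0$.\\
(b) For every $r>0$, we have $r\sqrt{\log N(K,d,r)}\leq C\m(K)$.\\
(c) There is a Borel probability measure $\varpi$ on $K$ such that
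\[\sup_{x\in K}\int_0^\infty\sqrt{\log\frac{1}{\varpi(B(x,r))}}\,dr\leq C\m(K).\]
\end{theorem}

\end{document}
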